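\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\St}{\operatorname{St}}

\title{Chern numbers and Kosniowski's conjecture\\ for circle actions with few fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is about the number of fixed points of a circle action on a closed almost complex manifold of dimension $2n$. Kosniowski's conjecture predicts more than $n/2$ fixed points, as soon as there is one.

We prove this bound {\em asymptotically\/}: for every $\varepsilon>0$ and all large $n$ there are more than $(\frac12-\varepsilon)n$ fixed points. We do not obtain the exact inequality.

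The bound comes from a {\em divisibility theorem\/} for unitary manifolds. If the fixed points are isolated and carry at most $(\frac12-\varepsilon)n$ different systems of weights, then all Chern numbers are divisible by a power of $2$ which is exponentially large in $n$. The proof combines Adams operations and a $2$-adic study of integer-valued polynomials with a linear version of Kneser's addition theorem.
\end{abstract}

\section*{Introduction}

Let $M$ be a {\em unitary $S^1$-manifold\/} of dimension $2n$, i.e.\ a closed manifold with a circle action and an invariant stable almost complex structure. Assume that the fixed points are isolated. Each fixed point $P$ has a multiset $m_P=\{m_{P,1},\dots,m_{P,n}\}$ of nonzero integers, its {\em weights\/}, and a {\em sign\/} $\epsilon(P)=\pm1$. If $M$ is almost complex, then all signs are $+1$.

Kosniowski \cite{Ko2} conjectured that the number of fixed points of a non-bounding $M$ grows at least linearly with $n$, and he proposed the bound
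\begin{equation}\label{eq:Kos}\tag{Kos}
\#M^{S^1}>n/2\:.
\end{equation}
An almost complex $M$ with a fixed point does not bound, because $c_n[M]=\#M^{S^1}$. In this case (\ref{eq:Kos}) is therefore expected without any further assumption.

For almost complex $M$, two fixed points occur only for $n=1,3$ (compare \cite{Ko1,PT}), and three only for $n=2$ \cite{Ja}. If $c_1c_{n-1}[M]=0$, then Godinho, Pelayo and Sabatini \cite{GPS} obtain bounds which depend on the arithmetic of $n$, but which do not exceed $24$. The published bounds known to us which grow with $n$ need an additional hypothesis. For example $c_1^n[M]\neq0$ forces $n+1$ fixed points \cite{Ha}, and a nonzero Chern number given by an $r$-th power forces $r+1$ \cite{LL}. A recent account of the known cases is in \cite[sec.5]{CLY}.

We show that the constant $1/2$ in (\ref{eq:Kos}) is valid asymptotically for all almost complex manifolds. Let $k(M)\leq\#M^{S^1}$ be the number of {\em different\/} multisets $m_P$. Our main result is the

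\begin{thm}\label{thm:main}
For every $\delta<1/2$ there are $\rho>0$ and $n_0$ with the following property. Let $M$ be a unitary $S^1$-manifold of dimension $2n\geq 2n_0$ with isolated fixed points and $k(M)\leq\delta n$. Then every Chern number of $M$ is divisible by $2^{\lceil\rho n\rceil}$.
\end{thm}

\begin{cor}\label{cor:main}
Let $\varepsilon>0$, and let $n$ be sufficiently large. A circle action on a closed almost complex manifold of dimension $2n$, which preserves the almost complex structure and has a fixed point, has more than $(\frac12-\varepsilon)n$ fixed points.

The same bound holds for a unitary $S^1$-manifold $M$ of dimension $2n$, provided that $c_n[M]\neq0$, or the signature of $M$ is nonzero, or some Chern number of $M$ is odd.
\end{cor}

\begin{proof}
Suppose that there are at most $(\frac12-\varepsilon)n$ fixed points. Then $c_n[M]=\sum_P\epsilon(P)$ has absolute value less than $n$. So has the signature, which is also a sum of signs over the fixed points \cite{AH2}. By Theorem \ref{thm:main} both numbers are divisible by $2^{\lceil\rho n\rceil}>n$, since Hirzebruch's $L$-polynomials have odd denominators. Hence both vanish, and all Chern numbers are even.
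\end{proof}

\begin{ex}
The sphere $S^6=G_2/SU(3)$ has an almost complex circle action with two fixed points. For the diagonal action on $M=(S^6)^l$ we have $n=3l$, $k(M)=n/3+1$ and $c_n[M]=2^{n/3}$. So the exponential order of divisibility in Theorem \ref{thm:main} cannot be improved in general.
\end{ex}

\begin{rem}
We do not prove (\ref{eq:Kos}) itself, and our compactness arguments give no explicit $n_0$. The constant $1/2$ enters through the number of monomials in an integer-valued polynomial. The even polynomials $\frac{2}{(2m)!}\prod_{i=0}^{m-1}(x^2-i^2)$ show that it is optimal at that step.
\end{rem}

Let us explain the main idea. The Adams operations $\psi^x$ turn a characteristic number containing the power sum $p_a$ of the Chern roots into an {\em integer-valued polynomial\/} of degree $a$ in $x$. If the number is not highly divisible by $2$, then about half of the coefficients of this polynomial are nonzero (Section \ref{sec:poly}). This gives about $a/2$ independent functions on the fixed point set. Arguments which deduce the existence of cohomology classes from the integrality of Adams operations go back to Adams, Atiyah and Hubbuck \cite{Ad,AA,Hu}.

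A characteristic number usually has several factors, and we have to add up their contributions. For this we apply the linear form of {\em Kneser's theorem\/}, due to Mirandola and Z\'emor \cite{MZ}, to functions on the fixed point set (Section \ref{sec:Kneser}). Section \ref{sec:large} treats the numbers which have a factor of degree comparable to $n$. If all factors are small, then we pass to a quotient ring with few elements in low degrees, and find a power of $2$ in each factor separately (Sections \ref{sec:thin} and \ref{sec:small}).

\tableofcontents

\section{The localization formula and the integrality theorem}\label{sec:prel}

We write $v$ for the $2$-adic valuation and its extensions, with $v(2)=1$. Let
\[\Lambda=\Z_2[c_1,c_2,\dots]=\bigoplus\nolimits_d\Lambda_d\]
be the ring of symmetric functions in $x_1,x_2,\dots$, graded by $\deg x_i=1$, with the power sums $p_d=\sum_i x_i^d$. Put $\Lambda_\Q=\Lambda\otimes\Q_2$, and let $\hL$ be its completion by degree. For $M$ as in the introduction, let $\varphi:\hL\to\Q_2$ be the evaluation of the part of degree $n$ on $[M]$.

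Let $\Omega$ be the set of the multisets $m_P$, so that $\#\Omega=k:=k(M)$. An element of $\Lambda_\Q$ defines a function on $\Omega$, which we denote by the same letter. For real $d\geq0$ let $F_d\subset\Q_2^\Omega$ be the space of functions coming from elements of degree $\leq d$, and put
\[\ell(f):=\sum_P\frac{\epsilon(P)\,f(m_P)}{m_{P,1}\cdots m_{P,n}}\qquad(f\in\Q_2^\Omega)\:.\]
The {\em localization formula\/} \cite{AB,BV} says that
\begin{equation}\label{eq:loc}\tag{loc}
\ell(F_{n-1})=0\quad\text{and}\quad\ell(f)=\varphi(f)\ \text{ for $f$ homogeneous of degree $n$.}
\end{equation}

Let $\kappa:\Lambda\to\hL$ be the substitution $x_i\mapsto t_i:=e^{x_i}-1$. Let $R\subset\hL$ be the ring of symmetric power series in the $t_i$ with coefficients in $\Z_2$. The class $\kappa(c_j)$ is the Chern character of the $j$-th $\gamma$-operation on the reduced tangent bundle. Hence the {\em Riemann-Roch integrality theorem\/} \cite{AH1} gives
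\begin{equation}\label{eq:int}\tag{int}
\varphi(\zeta\cdot td)\in\Z_2\quad\text{for all $\zeta\in R$,}\qquad td:=\prod\nolimits_i\frac{x_i}{1-e^{-x_i}}\:.
\end{equation}
The proof of Theorem \ref{thm:main} uses only (\ref{eq:loc}) and (\ref{eq:int}).

For $x\in\Z_2$ the {\em Adams operation\/} $\psi^x$ multiplies the part of degree $d$ by $x^d$. It sends $t_i$ to $(1+t_i)^x-1$, so it preserves $R$. We put
\[\xi:=\kappa(p_1)=\sum\nolimits_{d\geq1}p_d/d!\:,\quad\text{and note that}\quad(\psi^2\xi-\xi^2)/2=\xi-\kappa(c_2)\in R\:.\]

\begin{lem}\label{lem:den}
Let $f\in\Lambda_d$.
\begin{enumerate}
\item $\kappa(f)=\sum_{s\geq0}2^{-s}f^{(s)}$ with $f^{(s)}\in\Lambda_{d+s}$ and $f^{(0)}=f$. Here $p_d^{(s)}\in\Z_2\,p_{d+s}$. The part of degree $s$ of $td$ lies in $2^{-s}\Lambda_s$.
\item $f\in2^{-d\lfloor\log_2D\rfloor}R+\hL_{>D}$ for every $D\geq1$. In particular the image of $R$ in $\hL/\hL_{>D}$ is a lattice.
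\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $(e^{2x}-1)/2x$ is a unit of $\Z_2[[x]]$. For (2), replace $x_i=\log(1+t_i)$ by its Taylor polynomial of degree $D$.
\end{proof}

By a {\em $b$-monomial\/} we mean a product of factors taken from $c_1,\dots,c_b$ and $p_{b+1},p_{b+2},\dots$. Put $\beta(b):=(1+\log_2(b+1))/(b+1)$.

\begin{lem}\label{lem:split}
Every element of $\Lambda_d$ is a linear combination of $b$-monomials of degree $d$ with coefficients of valuation $\geq-\beta(b)d$.
\end{lem}

\begin{proof}
Define the Witt coordinates $w_i\in\Lambda_i$ by $\prod_i(1-x_is)=\prod_i(1-w_is^i)$. They generate $\Lambda$, the element $w_i$ is a polynomial in $c_1,\dots,c_i$, and
\[w_i=p_i/i-\sum\nolimits_{j\mid i,\ j<i}(j/i)\,w_j^{i/j}\:.\]
It suffices to show by induction that for $i>b$ the coefficients of $w_i$ have valuation $\geq1-\beta i$, where $\beta=\beta(b)$. The first term and the terms with $j\leq b$ have valuation $\geq-\log_2i\geq1-\beta i$. For $j>b$ and $q=i/j$ we get at least $-v(q)+q(1-\beta j)\geq1-\beta i$.
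\end{proof}

\section{Coefficients of integer-valued polynomials}\label{sec:poly}

We use the estimate $i-\log_2(i+1)\leq v(i!)\leq i$, and Cauchy's inequalities over $\overline{\Q}_2$. The leading coefficient of an integer-valued polynomial of degree $a$ has valuation $\geq-a$. The following theorem concerns polynomials which are close to this extreme.

\begin{thm}\label{thm:poly}
For every $\varepsilon>0$ there are $\theta>0$ and $a_0$ with the following property. Let $a\geq a_0$ and $f=\sum_{d\leq a}f_dx^d\in\Q_2[x]$, with $f(\Z_2)\subset\Z_2$ and $v(f_a)\leq-(1-\theta)a$.
\begin{enumerate}
\item Every interval $I\subset[a/2,a]$ contains at least $|I|/2-\varepsilon a$ integers $d$ with $v(f_d)\leq-(1-\varepsilon)a$.
\item For every $a'\leq a$ there are at least $a'/2-\varepsilon a$ integers $d\in[1,a']$ with $f_d\neq0$.
\end{enumerate}
\end{thm}

We shall split $f$ according to the residue classes of the exponents modulo $2^j$, and apply the next lemma to each class.

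\begin{lem}\label{lem:class}
Let $\sigma\geq1$. Consider a sequence of integers $m\to\infty$ and Laurent polynomials $G=\sum g_du^d$ over $\Q_2$, with exponents of size $O(m)$. Assume that, with uniform error terms,
\begin{itemize}
\item[(a)] $v(g_d)\geq\sigma\cdot\operatorname{dist}(d,[0,m])-o(m)$ for all $d$,
\item[(b)] $v(G(u))\geq2m-o(m)$ for all $u\in\overline{\Q}_2$ with $v(u-1)\geq2$,
\item[(c)] $v(g_{d_0})\leq o(m)$ for some $d_0$.
\end{itemize}
Then there are exponents $d$ of both parities with $v(g_d)\leq o(m)$. Moreover, let $0<\gamma<1$ and assume $\sigma>6\log_2(3/\gamma)+15$. Then $v(g_d)\leq o(m)$ for all but $\gamma m$ of the integers $d\in[0,m]$.
\end{lem}

\begin{proof}
Choose integers $E=o(m)$ with $E\geq(\log m)^2$ which bound the three error terms, and let $m$ be large. Cauchy's inequalities for $G(1+z)$ and (b) give
\[v\Bigl(\sum\nolimits_dg_d\tbinom di\Bigr)\geq2(m-i)-E\qquad(i\geq0)\:.\]
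A polynomial $Q\in\Z[X]$ is an integral combination of the $i!\binom Xi$ with $i\leq\deg Q$. So for $\deg Q\leq3m$ we have
\begin{equation}\label{eq:moment}
v\Bigl(\sum\nolimits_dg_dQ(d)\Bigr)\geq2m-\deg Q-2E\:.
\end{equation}

Let $2E\leq s\leq m$ and $W=[-s,m+s]\cap\Z$, and put $w=m+2s$. Then $d_0\in W$ by (a). Let $O\subset[0,m]\setminus\{d_0\}$ be a set of more than $4s+3E$ integers. We claim that
\begin{equation}\label{eq:star}
v(g_d)\leq4E+\sum\nolimits_{e\in O\setminus\{d\}}v(d-e)\quad\text{for some $d$ with $d\in O$ or $d\notin W$.}
\end{equation}
Take $Q=\prod(X-e)$, with $e$ running over $W\setminus(O\cup\{d_0\})$. It has degree $w-\#O$. By (\ref{eq:moment}) the sum $\sum g_dQ(d)$ has valuation at least $w+\#O-4s-2E>w+E$. But $Q(d_0)$ divides a number $i!\,(w-i)!$, so the term with $d=d_0$ has valuation $\leq w+E$. Hence there is a second such term, and its index satisfies $d\in O$ or $d\notin W$. For this $d$ the product of the $d-e$ over $e\in W\setminus\{d\}$ is divisible by some $i!\,(w-i)!$. After removing the factor $d-d_0$ it still has valuation $\geq w-3E$. This proves (\ref{eq:star}).

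For the first assertion take $s=6E$, and let $O$ consist of $28E$ consecutive integers of the parity opposite to $d_0$. If the integer $d$ in (\ref{eq:star}) had the parity of $d_0$, then $d\notin W$ and $v(g_d)\leq4E$, contrary to (a). So it has the opposite parity, and $v(g_d)\leq4E+2\#O+E=o(m)$.

For the second assertion put $A=\log_2(3/\gamma)+2$. Suppose that more than $\gamma m$ integers $d\in[0,m]$ satisfy $v(g_d)>(12A+5)E$. Choose a set $O$ of $12E$ of them inside an interval of length at most $3\#O/\gamma$. A residue class modulo $2^j$ contains at most $\min(\#O,\,1+3\#O/(2^j\gamma))$ elements of $O$. Hence the sum in (\ref{eq:star}) is at most $A\cdot\#O+E$. With $s=2E$ we get $v(g_d)\leq(12A+5)E$. This is impossible for $d\in O$ by the choice of $O$, and for $d\notin W$ by (a), since $2\sigma-1>12A+5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Arguing by contradiction, it suffices to prove (1) and (2) for the late terms of a sequence with $a\to\infty$ and $v(f_a)\leq-a+o(a)$. Fix $h\geq0$ and put
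\[N:=a/2^{h+1}\:,\qquad g(x)=\sum g_dx^d:=2^{\lfloor2N\rfloor}f(2^hx)\:.\]
For $x\in\overline{\Q}_2$ with $v(x)\geq-1$ let $\nu_0=\min(v(x),1)$ and $\nu_1=\min(v(x-1),1)$. We claim that
\begin{equation}\label{eq:disc}
v(g(x))\geq N(\nu_0+\nu_1)-O(1)\:.
\end{equation}
Indeed, $f$ is a $\Z_2$-combination of the $\binom xi$ with $i\leq a$. If $2^h\nmid j$, then $v(2^hx-j)\geq v(j)$. If $j=2^hj'$, then $v(2^hx-j)$ is at least $h+\nu_0$ or $h+\nu_1$, according to the parity of $j'$. Moreover $\sum_{0\leq j<i}\min(v(j),h)\geq i(1-2^{-h})$. Therefore
\[v\tbinom{2^hx}{i}\geq\frac{i}{2^{h+1}}(\nu_0+\nu_1-2)-O(1)\geq N(\nu_0+\nu_1-2)-O(1)\:,\]
which gives (\ref{eq:disc}). Cauchy's inequalities for $v(x)=1,0,-1$ now show that
\[v(g_d)\geq\operatorname{dist}(d,[N,2N])-O(1)\:.\]

For fixed $j\geq1$ and an integer $r\in[N,N+2^j)$ put $G(u)=\sum_eg_{r+2^je}u^e$. Then
\[x^rG(x^{2^j})=2^{-j}\sum\nolimits_{\omega^{2^j}=1}\omega^{-r}g(\omega x)\:.\]
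If $v(u-1)\geq2$, then every $2^j$-th root $x$ of $u$ has $v(x-1)\geq2^{1-j}$. This is because $v(x^2-1)=2v(x-1)$ whenever $v(x-1)<1$. So $G$ satisfies (a) and (b) of Lemma \ref{lem:class}, with $m=\lfloor N/2^j\rfloor$ and $\sigma=2^j$.

Assume that some coefficient of $g$ has valuation $o(a)$. Then (c) holds for one class modulo $2$. By the first assertion of the lemma and induction, it holds for all subclasses modulo $2^j$ of this class. We apply the second assertion with $j$ large, and then let $\gamma$ tend to $0$ slowly. It follows that $v(g_d)=o(a)$ for all but $o(a)$ of the integers of one parity in $[N,2N]$.

Our assumption holds for $h=0$, by the hypothesis on $f_a$. If it holds for $h$, then $v(g_d)=o(a)$ for some $d=N+o(a)$. Passing to $h+1$ changes $v(g_d)$ by $d-N+O(1)$, so it holds for $h+1$ too. Now (1) follows from the case $h=0$, and (2) from the cases $h\leq\log_2(1/\varepsilon)+1$.
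\end{proof}

\section{Kneser's theorem for fixed point sets}\label{sec:Kneser}

Let $C$ be the algebra of $\Q_2$-valued functions on a finite set. For subspaces $S,T\subset C$ let $ST$ be the span of the products. The {\em stabilizer\/} of a subspace $W$ is the subalgebra $\St(W)=\{x\in C\mid xW\subset W\}$.

\begin{thm}[Mirandola-Z\'emor \cite{MZ}]\label{thm:Kneser}
If $S$ and $T$ contain $1$, then
\[\dim ST\geq\dim S+\dim T-\dim\St(ST)\:.\]
\end{thm}

Let $V_1,\dots,V_q$ contain $1$, and let $P$ be the stabilizer of $W=V_1\cdots V_q$. Every partial product of the spaces $PV_j$ has stabilizer exactly $P$. So by induction
\begin{equation}\label{eq:Kn}\tag{Kn}
\dim W-\dim P\geq\sum\nolimits_j(\dim PV_j-\dim P)\:.
\end{equation}
We draw two consequences from (\ref{eq:Kn}) and (\ref{eq:loc}).

\begin{lem}\label{lem:bins}
Let $b_1,\dots,b_q\geq0$ be integers with sum $\leq n-1$, and put $r_s=n-1-b_1-\dots-b_s$. Let $N_s$ be the number of integers $d\in[1,b_s]$ for which there are homogeneous elements $G_1,\dots,G_{s-1},H\in\Lambda$ with
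\[\deg G_j\leq b_j\:,\quad\deg H\leq r_{s-1}\quad\text{and}\quad\varphi(p_dG_1\cdots G_{s-1}H)\neq0\:.\]
Then $k\geq N_1+\dots+N_q$.
\end{lem}

\begin{proof}
Start with the constants $P_0=\Q_2$, and define
\[W_s:=P_{s-1}F_{b_s}F_{r_s}\subset P_{s-1}F_{r_{s-1}}\:,\qquad P_s:=\St(W_s)\supset P_{s-1}\:.\]
Then $W_s=(P_sF_{b_s})(P_sF_{r_s})$, and Theorem \ref{thm:Kneser} gives
\[\dim P_{s-1}F_{r_{s-1}}-\dim P_{s-1}\geq(\dim P_{s-1}F_{b_s}-\dim P_{s-1})+(\dim P_sF_{r_s}-\dim P_s)\:.\]
By summation it suffices to show that the first bracket is $\geq N_s$. From (\ref{eq:loc}) and $F_{b_s}P_sF_{r_s}\subset P_{s-1}F_{r_{s-1}}$ we get by induction
\[\ell(F_{b_1}\cdots F_{b_{s-1}}P_{s-1}F_{r_{s-1}})=0\:.\]
So for $d$ as in the lemma, the functional $\ell(G_1\cdots G_{s-1}H\,\cdot\,)$ vanishes on $P_{s-1}+F_{d-1}$, but not on $p_d$. Hence the chain of the spaces $P_{s-1}+F_d$ has a jump at each such $d$.
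\end{proof}

For a graded ideal $J\subset\Lambda_\Q$ we write $B=\Lambda_\Q/J$. Given $\delta'<1/2$ and $0<\tau<1/4$, we call $J$ {\em thin at\/} the positive integer $a$ if
\begin{equation}\label{eq:thin}\tag{thin}
\tau a+\sum\nolimits_{\tau a<d\leq a'}\dim B_d\leq\delta'a'\quad\text{for some real $a'\in[a/2,a]$.}
\end{equation}

\begin{lem}\label{lem:thin}
For $0<\delta<\delta'<1/2$ there are $\tau\in(0,1/4)$ and $\eta\in(0,1/6)$ with the following property. Assume $k\leq\delta n$. Let $d_1,\dots,d_r$ be positive integers with sum $n-u$, where $0\leq u\leq2\eta n$. Put
\[I:=\Lambda_{\geq d_1}\cdots\Lambda_{\geq d_r}\:,\qquad J:=\{f\in\Lambda_\Q\mid\varphi(fI)=0\}\:.\]
Then $J$ is thin at every integer $a$ with $\max_id_i\leq a\leq\eta n$.
\end{lem}

\begin{proof}
Choose first a large integer $K$, then a large integer $Q>4K$, and then a small $\eta\leq1/(16Q^2)$, such that
\begin{equation}\label{eq:const}
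\frac{2K}{Q}+\frac{\delta\,(1+2/Q)}{(1-4/K)(1-5\eta-2K\eta)}\leq\delta'\:.
\end{equation}
We put $\tau=K/Q$.

{\em Step 1: the generators of $I$.} Collect the $d_i$ into groups with sum $\leq a$, all but at most one of which have sum $>a/2$. There are at least $n/2a$ of the latter. So for some $a'\in[a/2,a]$, at least $n/(2Qa)$ groups have their sum in $[a',a'+a/2Q]$. Put $e=a'+a/Q\leq2a$.

In degrees $\leq n$ the ideal $I$ is spanned by products with one homogeneous factor for each group. The degree of a factor is at least the sum of its group, and the total excess is at most $u$. Thus at most $2Qu/a\leq n/(4Qa)$ factors have excess $>a/2Q$. Note that $n/(4Qa)\geq K$. Moreover the factors of degree $>2a$ have total degree $\leq2u$. So each of these products can be written as
\begin{equation}\label{eq:test}
G_1\cdots G_K\cdot G\cdot H\:,\qquad a'\leq\deg G_i\leq e\:,\quad\deg H\leq2u\:,
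\end{equation}
where $G$ is a product of homogeneous elements of degree $\leq2a$.

{\em Step 2: a smaller set of points.} Let $C\subset\Q_2^\Omega$ be the subalgebra generated by $F_{2a}$. It is the algebra of functions on a quotient set of $\Omega$. Let $F'_x\subset C\cap F_x$ be spanned by the products of homogeneous elements of degree $\leq2a$ with total degree $\leq x$. Put $m=n-1-2u$, and let $\mathcal L$ be the space of functionals on $C$ which vanish on $F'_m$. From now on we restrict all functions in $C$ to the union of the supports of the elements of $\mathcal L$. The functionals in $\mathcal L$ remain defined. They include $\ell(H\,\cdot\,)$ for $H$ as in (\ref{eq:test}), by (\ref{eq:loc}). If $\mathcal L=0$, then $B_d=0$ for $d\leq a'$ and we are done.

Let $W=(F_e)^K$ and $P=\St(W)$. Let $f$ be homogeneous of degree $d$ with $\tau a<d\leq a'$, and suppose that $f\in F_{d-1}+P$. For a product (\ref{eq:test}) of degree $n-d$ we have $PG_1\cdots G_K\subset W$ and
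\[Ke+\deg G\leq n-\deg H-(d-\tau a)<n-\deg H\:.\]
Hence $fG_1\cdots G_KG\in F'_{n-1-\deg H}$, and $\ell(H\,\cdot\,)$ vanishes on this space. This shows $f\in J$. Together with (\ref{eq:Kn}) we get
\begin{equation}\label{eq:first}
\sum\nolimits_{\tau a<d\leq a'}\dim B_d\leq\dim PF_e-\dim P\leq\frac{\dim V}{K}\:,\qquad V:=F'_{Ke}\supset W\:.
\end{equation}

{\em Step 3: a bound for $\dim V$.} Let $q=\lfloor m/Ke\rfloor$ and $P'=\St(V^q)$. Let $\iota$ be a minimal idempotent of $P'$. There is a $\lambda\in\mathcal L$ with $\lambda(\iota C)\neq0$, whereas $\lambda(\iota V^q)\subset\lambda(F'_m)=0$. So $\iota V\neq\iota C$. The spaces $\iota(F_{2a})^j$ increase strictly until they reach $\iota C$, and they lie in $\iota V$ for $j\leq K/4$. Therefore $\dim\iota V>K/4$, and so $\dim P'\leq(4/K)\dim P'V$. Now (\ref{eq:Kn}) gives
\[k\geq\dim V^q\geq q\,(1-4/K)\dim V\:.\]
Finally $Kqe\geq(1-5\eta-2K\eta)n$, $e\leq(1+2/Q)a'$ and $\tau a\leq(2K/Q)a'$. So (\ref{eq:thin}) follows from (\ref{eq:first}) and (\ref{eq:const}).
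\end{proof}

\section{Chern numbers with a large factor}\label{sec:large}

Let $f,f'\in\Lambda$ be homogeneous. We call $f'$ an {\em enlargement\/} of $f$ if $\deg f'\geq\deg f$, and if $f'$ is a power sum whenever $f$ is one. Given a product $p_af_1\cdots f_r$ of homogeneous elements of total degree $n$, we call $d$ {\em $\theta$-good\/} if
\[v(\varphi(p_df'_1\cdots f'_rh))\leq\theta n\]
for some enlargements $f'_j$ of the $f_j$ and some homogeneous $h\in\Lambda$.

\begin{lem}\label{lem:chain}
For all $\varepsilon,\theta>0$ there is a $\theta_0>0$ such that the following holds for large $n$. If $v(\varphi(p_af_1\cdots f_r))\leq\theta_0n$, then for every $b\leq a$ at least $b/2-\varepsilon n$ integers in $[1,b]$ are $\theta$-good.
\end{lem}

\begin{proof}
We may assume $a\geq\varepsilon n$. By (\ref{eq:int}) the polynomial
\[\sum\nolimits_{d\leq a}A_dx^d:=\varphi\bigl(\psi^x(\xi)\,\kappa(f_1\cdots f_r)\,td\bigr)\]
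maps $\Z_2$ to $\Z_2$, and $a!A_a=\varphi(p_af_1\cdots f_r)$. By Lemma \ref{lem:den}(1), $2^{a-d}d!A_d$ is a $\Z_2$-combination of numbers $\varphi(p_df'_1\cdots f'_rh)$. So $v(A_d)\leq-(1-\theta')a$ implies that $d$ is $\theta'$-good. By Theorem \ref{thm:poly}(1) we obtain the following, for any given $\varepsilon',\theta'>0$. If $\theta_0$ is small and $n$ is large, then every interval $I\subset[a/2,a]$ contains at least $|I|/2-\varepsilon'n$ integers which are $\theta'$-good.

In particular there is a $\theta'$-good $a_1\in[a/2,a/2+3\varepsilon'n]$. We repeat the argument with the corresponding product $p_{a_1}f'_1\cdots f'_rh$, treating $h$ as one more factor. Put $H=\lceil\log_2(1/\varepsilon)\rceil+2$ and $\varepsilon'=\varepsilon/(12H)$. After at most $H$ steps we reach a degree below $\varepsilon n$, and the intervals which have been used cover $[\varepsilon n,a]$. It remains to choose the thresholds of the $H$ steps in reverse order, starting from $\theta$.
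\end{proof}

\begin{thm}\label{thm:large}
For $\delta<1/2$ and $\eta>0$ there is a $\rho_1>0$ such that the following holds for large $n$. If $k\leq\delta n$, $a\geq\eta n$ and $h\in\Lambda_{n-a}$, then $v(\varphi(p_ah))\geq\rho_1n$.
\end{thm}

\begin{proof}
Consider sequences of manifolds with $n\to\infty$ and $k\leq\delta n$, together with $\lfloor\sqrt n\rfloor$-monomials $\mu$ of degree $n$ such that $v(\varphi(\mu))=o(n)$. Let $i_1\geq i_2\geq\cdots$ be the degrees of the factors of $\mu$, followed by zeros. Let $\Sigma\subset[0,1]^{\mathbb N}$ be the set of all limits $(\lim i_t/n)_{t\geq1}$ of such sequences. A diagonal argument shows that $\Sigma$ is closed, hence compact.

Suppose that the theorem is false. By Lemma \ref{lem:split}, $\Sigma$ then has an element with first coordinate $\geq\eta$. Let $(y_t)$ be the {\em lexicographically largest\/} element of $\Sigma$, and fix a sequence with this limit. If $y_t>0$, then the $t$-th factor of $\mu$ is the power sum $p_{i_t}$ for large $n$. Put $y=1-\sum_ty_t\geq0$.

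{\em Step 1: choice of the $b_s$.} Let $0<\varepsilon<1$. Choose $T$ with $y_T>0$ and $\sum_{t>T}y_t\leq\varepsilon$. Write $\max(y-\varepsilon,0)=Sz$, with an integer $S\geq0$ and $0<z<y_1$. Choose $\varepsilon'>0$ with $\varepsilon'<y_T$ and $(S+T)\varepsilon'\leq\varepsilon$, and put $\gamma=\varepsilon'/(2(S+T))$. We shall apply Lemma \ref{lem:bins} to
\[b_s=\lfloor zn\rfloor\ \ (s\leq S)\:,\quad b_{S+t}=i_t+\lfloor\gamma n\rfloor\ \ (1\leq t<T)\:,\quad b_{S+T}=i_T-\lceil\varepsilon'n\rceil\:.\]
For large $n$ these numbers are nonnegative, with sum $\leq n-1$.

{\em Step 2: the first factors cannot grow.} There is a $\theta>0$ with the following property, for large $n$ and all $t\leq T$. If $j_s\geq i_s$ for all $s<t$, and if
\[v(\varphi(p_{j_1}\cdots p_{j_{t-1}}h))\leq\theta n\quad\text{for some homogeneous $h\in\Lambda$,}\]
then $j_s\leq i_s+\gamma n$ for all $s<t$. Otherwise there are counterexamples with valuation $o(n)$ along a subsequence. Apply Lemma \ref{lem:split} to $h$ and pass to a further subsequence. We obtain an element of $\Sigma$ whose first $t-1$ coordinates are at least $y_1,\dots,y_{t-1}$ and have a larger sum. This contradicts the choice of $(y_t)$.

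{\em Step 3: the numbers $N_s$.} Let $s\leq S+T$. Put $t=1$ if $s\leq S$, and $t=s-S$ otherwise. We apply Lemma \ref{lem:chain} to the factor $p_{i_t}$ of $\mu$. It gives at least $\min(b_s,i_t)/2-2\varepsilon'n$ integers $d\in[\varepsilon'n,b_s]$ which are $\theta$-good. We claim that each of them is counted by $N_s$.

Let $p_d\mu'$ be the corresponding product. By Step 2, the enlargements of $p_{i_1},\dots,p_{i_{t-1}}$ are factors $G_j$ of $\mu'$ with
\begin{equation}\label{eq:fill}
b_j-\gamma n\leq\deg G_j\leq b_j
\end{equation}
for $S<j<s$. Next consider the factors of $\mu$ of degree $\leq\varepsilon\gamma n/4$. Their total degree is at least $yn-o(n)$. At most $2/\gamma$ of them have an enlargement of degree $>\gamma n$ in $\mu'$. So the factors of $\mu'$ of degree $\leq\gamma n$ have total degree $\geq Szn$. From these we form disjoint subproducts $G_1,\dots,G_S$, which again satisfy (\ref{eq:fill}). Then $\mu'=G_1\cdots G_{s-1}H$ with
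\[\deg H\leq n-d-(b_1+\dots+b_{s-1})+\varepsilon'n/2\leq r_{s-1}\:,\]
which proves the claim.

Now Lemma \ref{lem:bins} gives
\[k\geq\tfrac12\Bigl(Sz+\sum\nolimits_{t\leq T}y_t-\varepsilon'\Bigr)n-2\varepsilon n-o(n)\geq(\tfrac12-4\varepsilon)n\]
for large $n$. For small $\varepsilon$ this contradicts $k\leq\delta n$.
\end{proof}

\section{Divisibility in thin quotient rings}\label{sec:thin}

No manifold appears in this section. We fix $\delta'<1/2$ and $0<\tau<1/4$. For a graded ideal $J$ with quotient $B=\Lambda_\Q/J$, let $L_d\subset B_d$ be the intersection of $B_d$ with the image of $R$ in $B/B_{>d}$. It is a lattice in $B_d$, and a direct summand of this image. Moreover $L=\bigoplus_dL_d$ is a subring of $B$, which contains the image of $\Lambda$.

\begin{lem}\label{lem:pa}
There are $\rho_2>0$ and $a_0$ such that $p_a\in2^{\lceil\rho_2a\rceil}L$ whenever $a\geq a_0$ and $J$ is thin at $a$.
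\end{lem}

\begin{proof}
Take $\theta$ from Theorem \ref{thm:poly} for some $\varepsilon<(1/2-\delta')/2$, and put $\rho_2=\theta/2$. If the assertion fails for $a$, then there is a functional $\lambda$ on $B/B_{>a}$ with $\lambda(R)\subset\Z_2$ and $v(\lambda(p_a))<\rho_2a$. For large $a$ the theorem applies to the polynomial $\lambda(\psi^x\xi)=\sum_d\lambda(p_d)x^d/d!$. Hence $B_d\neq0$ for more than $\delta'a'$ integers $d\in[1,a']$, for every $a'\in[a/2,a]$. This contradicts (\ref{eq:thin}).
\end{proof}

For classes of bounded degree we need exact estimates instead of asymptotic ones. We begin with the case of one variable. The interpolation nodes below are chosen as in Bhargava's theory of $p$-orderings \cite{Bh}.

\begin{lem}\label{lem:curve}
There is an absolute constant $\rho_3>0$ with the following property. Let $K\supset\Q_2$ be a valued field with valuation ring $\mathcal O$. Let $\pi:\Lambda_\Q\to K[y]$ be a homomorphism of graded $\Q_2$-algebras with image in $K[y^g]$, where $g\geq3$. Let $S\subset K[[y]]$ be the $\mathcal O$-span of $\pi(R)$. If the lowest nonzero coefficient of every nonzero element of $S$ lies in $\mathcal O$, then the coefficient of $\pi(c_d)$ has valuation $\geq\rho_3d$ for all $d$.
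\end{lem}

\begin{proof}
Replacing $g$ by a divisor, we may assume that $g$ is odd or $g=4$. Put $Y=y^g$ and write $\xi=\sum_{m\geq1}a_mY^m$ for $\pi(\xi)$. By Newton's formula
\[\sum\nolimits_d\pi(c_d)=\exp\Bigl(\sum\nolimits_m\pm(gm-1)!\,a_mY^m\Bigr)\:.\]
Since $v(j!)\leq j$, it is enough to show that
\[\Delta_m:=v((gm-1)!)+v(a_m)-1\geq\rho_3gm\:.\]

Let $\zeta=\sum_{i\geq1}\zeta_iY^i\in S$. We regard $\psi^x\zeta\in S$ as a function of $X=x^g$, and take its divided difference at distinct nodes $X_0=0,X_1,\dots,X_m$. The result is $\zeta_mY^m+\cdots$. Therefore
\[v(\zeta_m)\geq-e_m\:,\qquad e_m:=\max_{i\geq1}\ \sum\nolimits_{j\neq i}v(X_i-X_j)\:.\]

{\em Let $g$ be odd.} With $x=0,1,3,\dots,2m-1$ we get $e_m=m-1+v((m-1)!)$. Put $h=(g-1)m/2\geq m$. Since $(2h)!\,(m-1)!$ divides $(gm-1)!$, we have
\[\Delta_m\geq v((2h)!)-m\geq v(h!)\:.\]
This is at least $gm/9$, unless $g=3$ and $m=1$. In that case use
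\[(\psi^2\xi-\xi^2)/2-4\xi=(28a_2-a_1^2/2)Y^2+\cdots\in S\:.\]
As $v(a_2)\geq-1$, we get $\Delta_1=v(a_1)\geq1/2$.

{\em Let $g=4$.} Put $m_2=\lfloor m/3\rfloor$ and $m_1=m-m_2$. We take for $x$ the numbers $0$, $1+4i$ with $0\leq i<m_1$, and $2+8i$ with $0\leq i<m_2$. A nonzero even node contributes at most $9m_2-5$. Since $m_1\geq2m_2$, the maximum is attained at an odd node, and
\[e_m=4(m_1-1)+v((m_1-1)!)\:,\qquad(e_1,e_2,e_3,e_4)=(0,4,4,9)\:.\]
From $v((4m-1)!)=3m-2+v((m-1)!)$ we obtain
\[\Delta_m\geq4m_2-m+1+v\bigl((m-1)!/(m_1-1)!\bigr)\:.\]
This is at least $(m-5)/3$, and it is positive for $m=3,4,5$. It remains to bound
\[\alpha:=\Delta_1=v(a_1)\geq0\quad\text{and}\quad t:=\Delta_2=v(a_2)+3\]
away from zero. The element $z=(\psi^2\xi-\xi^2)/2-8\xi$ of $S$ has the coefficients
\[z_1=0\:,\qquad z_2=120a_2-a_1^2/2\in\mathcal O\:,\qquad z_3=2040a_3-a_1a_2\:.\]
So $w=z_2\xi^2-a_1^2z$ lies in $S$. We have $w_1=w_2=0$ and
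\[w_3=240a_1a_2^2-2040a_1^2a_3\:,\qquad w_4=z_2(a_2^2+2a_1a_3)-a_1^2z_4\:.\]
From $w_3\in\mathcal O$ and $v(a_3)\geq-4$ we get $\alpha+2t-2\geq\min(0,2\alpha-1)$. If $\alpha<1/2$, then $z_2\in\mathcal O$ forces $t=2\alpha-1$, and this inequality becomes $\alpha\geq1$. Hence $\alpha\geq1/2$, $t\geq0$ and $\alpha\geq2-2t$.

Suppose that $t<1/7$. Then $v(z_2)=t$. The three terms of $w_4$ have valuations $3t-6$, $\geq-3$ and $\geq2\alpha-9\geq-5-4t$. So $v(w_4)=3t-6<-4$. But $\psi^3w-3^{12}w=80\cdot3^{12}w_4Y^4+\cdots$ lies in $S$, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:spectral}
Assume that $J$ is thin at all large $a$, and let $d\geq1$. Then $c_d^N\in2^{\lceil\rho_3dN/2\rceil}L$ for all large $N$.
\end{lem}

\begin{proof}
Since $\tau<1/4$, we have $\dim B_{\leq D}=O(D)$. We may assume $B\neq0$. Give $B$ the submultiplicative norm with unit ball $L$. It suffices to show that the spectral radius of $c_d$ is at most $2^{-\rho_3d}$.

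In a commutative Banach ring, the spectral radius of an element is the maximum of its values under the bounded multiplicative seminorms \cite[thm.1.3.1]{Be}. So let $ev:B\to K$ be a homomorphism to a valued extension field of $\Q_2$, with $ev(L)\subset\mathcal O$ and $ev(c_d)\neq0$. We have to show that $v(ev(c_d))\geq\rho_3d$. We check the hypotheses of Lemma \ref{lem:curve} for $\pi(f)=ev(f)\,y^{\deg f}$.

The degrees $j$ with $ev(B_j)\neq0$ form a semigroup, which contains all large multiples of its greatest common divisor $g$. So (\ref{eq:thin}) gives $1/g\leq\delta'$, and $g\geq3$.

Now extend the scalars from $\Q_2$ to $K$. Let $\zeta\in R\otimes\mathcal O$, with homogeneous components $\zeta_j\in B_j\otimes K$, and let $\pi(\zeta)=Ay^D+\cdots$ with $A\neq0$. We must show $A\in\mathcal O$. This is clear for $D=0$, so let $D\geq1$. For $0<j<D$ we have $ev(\zeta_j)=0$. Because $B$ has linear growth, there is a nontrivial homogeneous polynomial relation between $c_d$ and $\zeta_j$. Taking out the largest power of $\zeta_j$, it reads $\sigma_j\zeta_j^{s_j}=0$, with $\sigma_j$ homogeneous and $ev(\sigma_j)\neq0$.

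Put $\sigma=\prod_j\sigma_j$ and $e=\deg\sigma+DN$. There is a constant $C$, independent of $N$, such that $\sigma\zeta^N$ has no components of degree $<e-C$. By Lemma \ref{lem:den}(2), it lies in $2^{-O(\log N)}R\otimes\mathcal O$ modulo $J$ and degrees $>e$. The operator $\prod_{i=1}^C(\psi^3-3^{e-i})$ removes its components of degree $<e$. It multiplies the component of degree $e$ by a number whose valuation does not depend on $N$. So this component lies in $2^{-O(\log N)}L_e\otimes\mathcal O$. Its image under $ev$ is $ev(\sigma)A^N$. For $N\to\infty$ we get $v(A)\geq0$.
\end{proof}

\begin{cor}\label{cor:small}
For every $b$ there are $D$ and $C$ with the following property. If $J$ is thin at all integers $a\in[b,D]$, then every monomial of degree $u$ in $c_1,\dots,c_b$ lies in $2^{\lceil\rho_3u/2-C\rceil}L$.
\end{cor}

\begin{proof}
The graded ideals form a compact space, namely a closed subset of the product of the Grassmannians of the spaces $\Lambda_d\otimes\Q_2$. Thinness at $a$ is a closed condition. Let $U_N$ be the set of ideals with $c_d^N\in2^{\lceil\rho_3dN/2\rceil}L$ for all $d\leq b$. The condition for $d$ says that the subspace $J_{\leq dN}$ meets a given coset of the lattice defined by $R$ in $\hL/\hL_{>dN}$. So $U_N$ is open. Also $U_N\subset U_{NN'}$, because $L$ is a ring.

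By Lemma \ref{lem:spectral} the $U_N$ cover the set of ideals which are thin at all $a\geq b$. By compactness, a single $U_N$ contains all ideals which are thin at the integers of a suitable interval $[b,D]$. Now divide the exponents of the monomial by $N$ with remainder.
\end{proof}

\section{Chern numbers with small factors}\label{sec:small}

\begin{thm}\label{thm:small}
For $0<\delta<1/2$ there are $\eta,\rho_4>0$ and $a_0$ with the following property. Let $b\geq a_0$, let $n$ be large in terms of $b$, and assume $k\leq\delta n$. Then $v(\varphi(\mu))\geq\rho_4n$ for every $b$-monomial $\mu$ of degree $n$ whose factors all have degree $\leq\eta n$.
\end{thm}

\begin{proof}
Fix $\delta'\in(\delta,1/2)$. Take $\tau,\eta$ from Lemma \ref{lem:thin}, and $\rho_2,a_0$ from Lemma \ref{lem:pa}. Write $\mu=\nu f_1\cdots f_r$, where $\nu$ is the product of the largest factors and has degree $u\in[\eta n,2\eta n]$. Let $I$ and $J$ be the ideals of Lemma \ref{lem:thin} for $d_i=\deg f_i$.

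We first note that
\begin{equation}\label{eq:L}
\varphi(xf_1\cdots f_r)\in\Z_2\quad\text{for all $x\in L_u$.}
\end{equation}
Indeed, all homogeneous components of $\kappa(f_1\cdots f_r)\,td$ lie in $I\otimes\Q_2$. So the functional $\varphi(\,\cdot\,\kappa(f_1\cdots f_r)\,td)$ factors over $B/B_{>u}$. It is integral on $R$ by (\ref{eq:int}), and on $B_u$ it is given by $x\mapsto\varphi(xf_1\cdots f_r)$.

Let $p_a$ with $a>b$ be a factor of $\nu$. Then $\max_id_i\leq a\leq\eta n$, so $J$ is thin at $a$ and Lemma \ref{lem:pa} applies. If $\nu$ has further factors, then all $d_i$ are $\leq b$. In this case $J$ is thin at every $a\in[b,\eta n]$, and for large $n$ Corollary \ref{cor:small} applies to the product of these factors. Altogether $\nu\in2^eL$ with $e\geq\min(\rho_2,\rho_3/2)\,u-C$, where $C$ does not depend on $n$. By (\ref{eq:L}) we can take $\rho_4=\min(\rho_2,\rho_3/2)\,\eta/2$.
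\end{proof}

The constants $\eta$ and $\rho_4$ do not depend on $b$. This allows us to choose $b$ last, and to give the

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\delta>0$. Take $\eta,\rho_4,a_0$ from Theorem \ref{thm:small}, and then $\rho_1$ from Theorem \ref{thm:large}. Put $\rho=\min(\rho_1,\rho_4)/2$, and fix $b\geq a_0$ with $\beta(b)\leq\rho$. Let $n$ be large. Then a factor of degree $>\eta n$ of a $b$-monomial is a power sum. So by one of the two theorems, every $b$-monomial $\mu$ of degree $n$ satisfies $v(\varphi(\mu))\geq2\rho n$. By Lemma \ref{lem:split} we conclude that $v(\varphi(f))\geq\rho n$ for every $f\in\Lambda_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J.F. Adams, {\em On Chern characters and the structure of the unitary group\/}, Proc. Cambridge Philos. Soc. 57 (1961).

\bibitem{AA} J.F. Adams and M.F. Atiyah, {\em $K$-theory and the Hopf invariant\/}, Quart. J. Math. Oxford 17 (1966).

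\bibitem{AB} M.F. Atiyah and R. Bott, {\em The moment map and equivariant cohomology\/}, Topology 23 (1984).

\bibitem{AH1} M.F. Atiyah and F. Hirzebruch, {\em Riemann-Roch theorems for differentiable manifolds\/}, Bull. Amer. Math. Soc. 65 (1959).

\bibitem{AH2} M.F. Atiyah and F. Hirzebruch, {\em Spin-manifolds and group actions\/}, in: Essays on Topology and Related Topics, Springer (1970).

\bibitem{Be} V.G. Berkovich, {\em Spectral theory and analytic geometry over non-Archimedean fields\/}, Amer. Math. Soc. (1990).

\bibitem{BV} N. Berline and M. Vergne, {\em Classes caract\'eristiques \'equivariantes. Formule de localisation en cohomologie \'equivariante\/}, C. R. Acad. Sci. Paris 295 (1982).

\bibitem{Bh} M. Bhargava, {\em $P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings\/}, J. Reine Angew. Math. 490 (1997).

\bibitem{CLY} R. Chen, Z. L\"u and L. Yang, {\em Reduced characteristic number criteria for $T^k$- and $(\Z_2)^k$-equivariant bordisms\/}, arXiv:2607.01889.

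\bibitem{GPS} L. Godinho, \'A. Pelayo and S. Sabatini, {\em Fermat and the number of fixed points of periodic flows\/}, Commun. Number Theory Phys. 9 (2015).

\bibitem{Ha} A. Hattori, {\em $S^1$-actions on unitary manifolds and quasi-ample line bundles\/}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 31 (1984).

\bibitem{Hu} J.R. Hubbuck, {\em Generalized cohomology operations and $H$-spaces of low rank\/}, Trans. Amer. Math. Soc. 141 (1969).

\bibitem{Ja} D. Jang, {\em Circle actions on almost complex manifolds with isolated fixed points\/}, J. Geom. Phys. 119 (2017).

\bibitem{Ko1} C. Kosniowski, {\em Holomorphic vector fields with simple isolated zeros\/}, Math. Ann. 208 (1974).

\bibitem{Ko2} C. Kosniowski, {\em Some formulae and conjectures associated with circle actions\/}, in: Topology Symposium, Siegen 1979, Lecture Notes in Math. 788, Springer (1980).

\bibitem{LL} P. Li and K. Liu, {\em Some remarks on circle action on manifolds\/}, Math. Res. Lett. 18 (2011).

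\bibitem{MZ} D. Mirandola and G. Z\'emor, {\em Critical pairs for the product Singleton bound\/}, IEEE Trans. Inform. Theory 61 (2015).

\bibitem{PT} \'A. Pelayo and S. Tolman, {\em Fixed points of symplectic periodic flows\/}, Ergodic Theory Dynam. Systems 31 (2011).

\end{thebibliography}

\end{document}
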